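\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}

\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator{\poly}{poly}
\newcommand{\bE}{\mathbf{E}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\title{A quadratic potential function for hypergraph maximal independent set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Harris (2018) proved that a maximal independent set (MIS) of a rank-$r$ hypergraph with $n$ vertices and $m$ edges can be found deterministically in $(\log n)^{2^{r+3}+O(1)}$ time on $\poly(m,n)$ processors. That proof controls all degrees of the hypergraph by derandomizing concentration bounds for polynomials.

We give a short proof which uses no degree bounds and no concentration inequalities. The algorithm maintains edge weights, and its progress is measured by a bounded quadratic function of these weights. A first-moment calculation shows that this function grows in each round, and a small-bias space removes the randomness.

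The resulting running time is $(r \log n)^{O(1)}$. Together with a known rank reduction, this places hypergraph MIS in NC with no restriction on the rank, answering a question of Karp \& Ramachandran (1990).
\end{abstract}

\section{Introduction}
Consider a hypergraph $G=(V,E)$ with $n$ vertices and $m$ edges. It has \emph{rank} $r$ if no edge has more than $r$ vertices. A vertex set is \emph{independent} if it contains no edge, and it is a \emph{maximal independent set} (MIS) if, in addition, no proper superset of it is independent.

For graphs, NC algorithms for MIS have been known since the work of Karp \& Wigderson \cite{kw}, Luby \cite{luby} and Alon, Babai \& Itai \cite{abi}. Karp \& Ramachandran \cite{kr} asked about the parallel complexity of the problem in hypergraphs. Karp, Upfal \& Wigderson \cite{kuw} gave a randomized algorithm for general hypergraphs with about $\sqrt n$ rounds. Polylogarithmic time was reached in special cases, including rank three, by Dahlhaus, Karpinski \& Kelsen \cite{dkk}, and linear hypergraphs, by \L{}uczak \& Szyma\'nska \cite{ls}.

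For fixed rank, Kelsen \cite{kelsen} showed that an algorithm of Beame \& Luby \cite{bl} is in RNC; Bercea et al.\ \cite{bghs} extended the analysis to slowly growing rank. The work closest to ours is that of Harris \cite{harris}. Its two main results (Theorems 1.1 and 1.2 there) are a randomized algorithm on $O(n+m\log n)$ processors and a deterministic algorithm on $\poly(m,n)$ processors, each with running time $(\log n)^{2^{r+3}+O(1)}$. We know of no later simplification or improvement.

\textbf{Degrees and concentration.} When vertices join the independent set, the edges through them shrink, and so the number of small edges containing a given set can grow. The analyses in \cite{kelsen,bghs,harris} bound this growth for all sets at once, using tail bounds for polynomials. The slack needed for one edge size is then compounded at the next, which causes the large exponent.

\textbf{Deterministic algorithms.} To derandomize such an analysis, Harris proves new moment bounds for polynomials of almost-independent variables. These are turned into pessimistic estimators for each polynomial and all of its derivatives. A second family of estimators forces sets of high degree to collapse, and the two families are maintained by a joint induction over rounds and sub-rounds.

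\subsection{Our contributions}
We use a measure of progress which can only improve when edges shrink, so that degrees need not be controlled at all. Section~\ref{rand-sec} presents a randomized algorithm, analyzed by linearity of expectation.

\begin{theorem}\label{rand-thm}
An MIS of a rank-$r$ hypergraph can be found by a randomized algorithm in $2^r (r\log (mn))^{O(1)}$ expected time on $O(m+n)$ processors.
\end{theorem}

Each round depends on the expectation of a single polynomial, which makes the derandomization in Section~\ref{det-sec} routine.

\begin{theorem}\label{det-thm}
An MIS of a rank-$r$ hypergraph can be found deterministically in $(r\log(mn))^{O(1)}$ time on $\poly(m,n)$ processors.
\end{theorem}

All implied constants are absolute. A rank-$r$ hypergraph has at most $(n+1)^r$ distinct edges, so $\log(mn)=O(r\log n)$. Also $2^r r^{c}=O(2^{2^{r+3}})$ for any fixed $c$. Both running times are therefore at most $(\log n)^{2^{r+3}+O(1)}$, and the two main theorems of \cite{harris} follow in full. In Section~\ref{general-sec} we remove the dependence on the rank.

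\begin{theorem}\label{nc-thm}
An MIS of an arbitrary hypergraph can be found deterministically in $\polylog(mn)$ time on $\poly(m,n)$ processors.
\end{theorem}

Several ingredients come from earlier work. Marking vertices at random and then unmarking some of them is the scheme of \cite{luby,bl}. Progress is counted in decided vertices, as in \cite{gs,dkk}. Our quadratic form is a weighted version of the one in Janson's inequality \cite{janson}; a closely related form defines the $(p,R)$-Janson hypergraphs of Arag\~ao et al.\ \cite{acdfm}. Raising weights geometrically until every constraint is nearly tight is a standard method for packing problems \cite{ln,fgk}. Marks are generated from small-bias bits \cite{nn,aghp}, as they are in \cite{harris}, and the rank reduction is from \cite{bghs,harris}. The new idea is to keep one weighting for every sampling probability, and to add their values into a potential that grows as the independent set is built.

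\subsection{Notation}
We work on a PRAM. Edges are non-empty, and we may assume $m\ge 1$ and $r\le n$ for the input. We write $[\mathcal P]$ for the indicator of a statement $\mathcal P$.

For an independent set $I$, the \emph{residual hypergraph} $G_I$ has vertex set $V\setminus I$ and one edge $e\setminus I$ for each $e\in E$. Repeated and nested edges are all kept, so a weight assigned to an edge stays with it as it shrinks. The residual edges are non-empty, and $S \subseteq V \setminus I$ is independent in $G_I$ exactly when $I\cup S$ is independent in $G$. We write $G_I[U]$ for the hypergraph on $U$ formed by the edges of $G_I$ contained in $U$.

A vertex $v\notin I$ is \emph{free} if $\{v\}$ is not an edge of $G_I$. The set of free vertices can only shrink as $I$ grows, and it is empty exactly when $I$ is an MIS.

\section{The randomized algorithm}\label{rand-sec}
Our main task is to find an independent set that leaves at most $3n/4$ vertices free. In this section $m$ and $r$ need only be upper bounds on the number and size of the edges. Let $\theta$ be the largest power of two with $\theta\le 1/(512r^3)$, and set
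$$
s=\lceil \log_2(8rm)\rceil,\qquad P=\{1,\tfrac12,\tfrac14,\dots,2^{-s}\},\qquad \gamma=\frac{\theta}{128r^2s}.
$$
We call the elements of $P$ \emph{scales}.

\subsection{Measuring progress}
Let $H=G_I$ be a residual hypergraph. Sums over $e,f$ range over ordered pairs of edges of $H$, including $e=f$.

\begin{definition}
A \emph{weighting of $H$ at scale $p$} is a vector $y$ with $0\le y_e\le p^{|e|}$ for each edge $e$. Its \emph{value} is
$$
\Phi_p(y)=2\sum_e y_e-\sum_{e,f}K_{ef}\,y_ey_f,\qquad\text{where } K_{ef}=|e\cap f|\,p^{-|e\cap f|}.
$$
An edge $e$ is \emph{covered} if $(Ky)_e\ge 1/2$. The \emph{load} of a vertex $v$ is $\lambda_v=p^{-1}\sum_{e\ni v}y_e$. The vertex is \emph{heavy} if $\lambda_v\ge 1/(4r)$, and \emph{light} otherwise.
\end{definition}

The factor $|e\cap f|$ lets us split the quadratic term among the vertices:
\begin{equation}\label{q-eqn}
\Phi_p(y)=2\sum_e y_e-\sum_v Q_v,\qquad\text{where } Q_v=\sum_{e,f\ni v}p^{-|e\cap f|}y_ey_f\ \ge\ p\lambda_v^2 .
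\end{equation}

\begin{proposition}\label{basic-prop}
Let $y$ be a weighting of $H$ at scale $p$. Then $\Phi_p(y)\le pn$. If $S$ is independent in $H$, then $y$ is also a weighting of $H_S$, and its value there is at least its value in $H$.
\end{proposition}
\begin{proof}
Edges are non-empty, so $\sum_e y_e\le p\sum_v\lambda_v$. By (\ref{q-eqn}) we get $\Phi_p(y)\le p\sum_v(2\lambda_v-\lambda_v^2)\le pn$. Deleting $S$ from every edge can only increase $p^{|e|}$ and decrease $K_{ef}$.
\end{proof}

\noindent\textbf{Remark on the meaning of $\Phi_p$.} This interpretation is not used in the proofs. Let $R$ contain each vertex independently with probability $p$, and put $w_e=y_e\,p^{-|e|}[e\subseteq R]$ and $\ell_v=\sum_{e\ni v}w_e$. Then $\Phi_p(y)$ is the expectation of $2\sum_e w_e-\sum_v\ell_v^2$. If $R\setminus B$ is independent, this quantity is at most $\sum_{v\in B}(2\ell_v-\ell_v^2)\le|B|$. So $\Phi_p(y)$ is a lower bound on the expected number of vertices that must be deleted to make $R$ independent.

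\subsection{Algorithm overview}
We keep an independent set $I$ and, for each scale $p$, a weighting $y^{(p)}$ of $G_I$. The potential is
$$
\Phi=\sum_{p\in P}\frac{\Phi_p(y^{(p)})}{p}.
$$
It starts at zero and, by Proposition~\ref{basic-prop}, never exceeds $(s+1)n$.

Each round first raises the weights until all edges are covered. It then finds many vertices which are light at some scale $p/2$ and heavy at scale $p$, and samples them with probability $\theta p$. Because they are light at scale $p/2$, almost all of the sample can be added to $I$. Because they are heavy at scale $p$, adding them removes substantial terms $Q_v$ from (\ref{q-eqn}), once the weights have been shifted onto the edges that meet the sample.

\begin{algorithm}[H]
\caption{PHASE($G$). Edges, loads and coverage refer to the current hypergraph $H=G_I$.}
\begin{algorithmic}[1]
\State Set $I=\emptyset$, and $y^{(p)}=0$ for all $p\in P$.
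\While{more than $3n/4$ vertices are free}
\State\label{l-cover} For each $p\in P$, repeat until $y^{(p)}$ covers every edge: for all uncovered $e$ at once, set
$$y^{(p)}_e\leftarrow\max\bigl(2y^{(p)}_e,\ 2^{-s}p^{|e|}\bigr).$$
\State\label{l-top} Let $W^*$ be the set of free vertices light at scale $1$. If $|W^*|\ge n/4$, return $I\cup W^*$.
\State\label{l-scale} Choose $p\in P\setminus\{2^{-s}\}$ to maximize the size of
$$W=\{v : v\text{ is free, heavy at scale }p\text{, and light at scale }p/2\}.$$
\State\label{l-mark} Form $M\subseteq W$ by marking each vertex of $W$ independently with probability $\theta p$.
\State\label{l-alter} Let $S=\{v\in M: L_v<\frac1{2r}\}$, where $L_v=\sum_{f\ni v}(2/p)^{|f\cap M|}\,y^{(p/2)}_f$.
\State\label{l-weight} For each edge $e$, set $y^{(p)}_e\leftarrow [e\cap M\subseteq S]\;y^{(p)}_e\,\eta(e)$, with $\eta$ given by (\ref{eta-eqn}).
\State\label{l-add} Set $I\leftarrow I\cup S$.
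\EndWhile
\State Return $I$.
\end{algorithmic}
\end{algorithm}

The multipliers in line~\ref{l-weight} are
\begin{equation}\label{eta-eqn}
\eta(A)=\prod_{v\in A}\eta_v,\qquad
\eta_v=\begin{cases}1/p & \text{if } v\in M,\\ \beta & \text{if } v\in W\setminus M,\\ 1& \text{if } v\notin W,\end{cases}
\qquad \beta=\frac{1-\theta}{1-\theta p}\le 1 .
\end{equation}
The value of $\beta$ is chosen so that $\bE[\eta_v]=1$. A \emph{round} is one full execution of lines \ref{l-cover}--\ref{l-add}.

\subsection{Covering the edges}
\begin{proposition}\label{cover-prop}
At each scale, line~\ref{l-cover} ends after at most $s$ steps. It produces a weighting, and it does not decrease the value.
\end{proposition}
\begin{proof}
Write $y=y^{(p)}$. Since $(Ky)_e\ge p^{-|e|}y_e$, an uncovered edge has $y_e<p^{|e|}/2$, and so its new weight is at most $p^{|e|}$. Weights only grow, so covered edges stay covered. An edge updated $s$ times has $y_e\ge p^{|e|}/2$ and is covered. This bounds the number of steps.

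Suppose that a step changes $y$ to $y+d$. Then $0\le d_f\le y_f+2^{-s}p^{|f|}$ for all $f$. As $K_{ef}\,p^{|f|}\le r$, we have $(Kd)_e\le (Ky)_e+2^{-s}rm\le (Ky)_e+\frac18$. The vector $d$ is supported on edges with $(Ky)_e<\frac12$, and therefore
\[
\Phi_p(y+d)-\Phi_p(y)=\sum_e d_e\bigl(2-2(Ky)_e-(Kd)_e\bigr)\ge\sum_e d_e\bigl(2-\tfrac32-\tfrac18\bigr)\ge0. \qedhere
\]
\end{proof}

\begin{proposition}\label{indep-prop}
The set $W^*$ is independent in $H$, and so is $S$ for every choice of $M\subseteq W$.
\end{proposition}
\begin{proof}
An edge $e\subseteq W^*$ would have $(Ky^{(1)})_e=\sum_{v\in e}\lambda_v<\frac14$ at scale $1$, so it would be uncovered. An edge $e\subseteq S$ would satisfy
$$
\frac12>\sum_{v\in e}L_v=\sum_f|e\cap f|\,(2/p)^{|f\cap M|}\,y^{(p/2)}_f\ge\sum_f|e\cap f|\,(2/p)^{|e\cap f|}\,y^{(p/2)}_f,
$$
so it would be uncovered at scale $p/2$.
\end{proof}

\begin{proposition}\label{large-prop}
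The set chosen in line~\ref{l-scale} has $|W|\ge n/(2s)$.
\end{proposition}
\begin{proof}
Every edge through a free vertex has size at least two. At scale $2^{-s}$, a free vertex thus has load at most $m2^{-s}\le 1/(8r)$ and is light. Since line~\ref{l-top} did not return, more than $n/2$ free vertices are heavy at scale $1$. Each of them is heavy at $p$ and light at $p/2$ for at least one of the $s$ choices of $p$.
\end{proof}

\subsection{The gain in potential}
Fix the state after line~\ref{l-scale}. Write $y=y^{(p)}$, and let $y'$ be the vector that replaces it in line~\ref{l-weight}. Let $\mu_v$ be the load of $v$ at scale $p/2$, so that $\mu_v<1/(4r)$ on $W$. We will bound the new value from below by the following function of $M$:
$$
\Psi=2\sum_e y_e\,\eta(e)-\sum_v\Bigl(1-\tfrac12[v\in M]\Bigr)\widetilde Q_v-2Z,
$$
where
$$
\widetilde Q_v=\sum_{e,f\ni v}p^{-|e\cap f|}y_ey_f\,\eta(e\cup f),\qquad Z=4r\sum_{v\in M}(L_v-\mu_v).
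$$

\begin{proposition}\label{psi-prop}
For every $M\subseteq W$, the vector $y'$ is a weighting of $H_S$ at scale $p$, and its value in $H_S$ is at least $\Psi$.
\end{proposition}
\begin{proof}
Throughout, $e$ and $f$ denote edges of $H$. Put $z_e=y_e\,\eta(e)$ and $z(v)=\sum_{e\ni v}z_e$. If $y'_e\neq0$, then $e\setminus S=e\setminus M$ and $y'_e=z_e\le p^{|e|-|e\cap M|}=p^{|e\setminus S|}$. So $y'$ is a weighting of $H_S$.

We have $\eta(e)\eta(f)=\eta(e\cup f)\eta(e\cap f)$ and $\eta(e\cap f)\le p^{-|e\cap f\cap M|}$. Hence, for each vertex $v$,
\begin{equation}\label{z-eqn}
z(v)^2\le\sum_{e,f\ni v}p^{-|(e\cap f)\setminus M|}z_ez_f\le\widetilde Q_v .
\end{equation}
By (\ref{q-eqn}) and (\ref{z-eqn}), the quadratic term in the value of $y'$ is at most $\sum_{v\notin M}\widetilde Q_v$. The vectors $y'$ and $z$ differ only on edges that meet $M\setminus S$. So the value of $y'$ is at least
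$$
2\sum_e z_e-\sum_{v\in M\setminus S}2z(v)-\sum_{v\notin M}\widetilde Q_v .
$$
Since $(z(v)-2)^2\ge0$, we have $2z(v)\le\frac12z(v)^2+2\le\frac12\widetilde Q_v+2$. The middle sum is therefore at most $\frac12\sum_{v\in M}\widetilde Q_v+2|M\setminus S|$.

Finally, $L_v-\mu_v\ge0$ for all $v\in M$, and $L_v-\mu_v\ge1/(4r)$ for $v\in M\setminus S$. Thus $|M\setminus S|\le Z$.
\end{proof}

\begin{proposition}\label{gain-prop}
With $M$ drawn as in line~\ref{l-mark}, we have $\bE[\Psi]\ge\Phi_p(y)+p\gamma n$.
\end{proposition}
\begin{proof}
The variables $\eta_v$ are independent with mean one, and $\eta_v[v\in M]$ has mean $\theta$ for $v\in W$. It follows that $\bE[\eta(e)]=1$ and $\bE[\widetilde Q_v]=Q_v$, and that $[v\in M]\widetilde Q_v$ has mean $\theta Q_v$ for $v\in W$. So
$$
\bE[\Psi]=\Phi_p(y)+\frac\theta2\sum_{v\in W}Q_v-2\bE[Z].
$$
Each $v\in W$ is heavy at scale $p$, so $Q_v\ge p/(16r^2)$ by (\ref{q-eqn}).

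To bound $\bE[Z]$, note that $(2/p)^{[u\in M]}$ has mean at most $1+2\theta$ for every vertex $u$. For $v\in W$ this gives
$$
\bE[L_v\mid v\in M]\le\mu_v(1+2\theta)^r\le\mu_v(1+4r\theta)\le\mu_v+\theta,
$$
where we used $2r\theta\le1$ and $\mu_v<1/(4r)$. Hence $\bE[Z]\le 4r\theta\cdot\theta p|W|$. Combining these bounds with $\theta\le1/(512r^3)$ and Proposition~\ref{large-prop},
\[
\bE[\Psi]-\Phi_p(y)\ge\theta p|W|\Bigl(\frac1{32r^2}-8r\theta\Bigr)\ge\frac{\theta p|W|}{64r^2}\ge p\gamma n. \qedhere
\]
\end{proof}

\subsection{Producing the full MIS}
\begin{proof}[Proof of Theorem~\ref{rand-thm}]
By Proposition~\ref{indep-prop}, PHASE returns an independent set, and this set leaves at most $3n/4$ vertices free. To find an MIS, start with $I=\emptyset$ and repeatedly add the output of PHASE($G_I[U]$) to $I$, where $U$ is the set of free vertices. After $O(\log n)$ calls no vertex is free. It remains to bound the cost of one call.

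Consider one round. Line~\ref{l-cover} does not decrease $\Phi$, by Proposition~\ref{cover-prop}. Lines \ref{l-mark}--\ref{l-add} do not decrease the value at any scale other than $p$, by Proposition~\ref{basic-prop}. They increase the value at scale $p$ by at least $p\gamma n$ in expectation, by Propositions~\ref{psi-prop} and~\ref{gain-prop}. So, given any history, a round increases $\Phi$ by at least $\gamma n$ in expectation. If $N$ is the number of rounds, then $\gamma n\,\bE[\min(N,t)]\le(s+1)n$ for every $t$, and hence
$$
\bE[N]\le T:=(s+1)/\gamma=O(r^5s^2).
$$
We restart any call that exceeds $2T$ rounds. By Markov's inequality, at most two attempts are needed on average.

All arithmetic is exact. After $t$ rounds, the weights at scale $p$ are integer multiples of $2^{-s(r+1)}D^{-rt}$, where $D=1/(\theta p)-1$ is an $O(s)$-bit integer. So all numbers have $\poly(r,\log(mn))$ bits.

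Apart from computing $Ky$, every step consists of sums and products over the at most $rm$ vertex--edge incidences. For $Ky$, the binomial theorem gives $jp^{-j}=\sum_{k=1}^j\binom jk c_k$ with $c_k=kp^{-1}(p^{-1}-1)^{k-1}$, and so
$$
(Ky)_e=\sum_{\emptyset\ne A\subseteq e}c_{|A|}\sum_{f\supseteq A}y_f .
$$
These sums can all be evaluated by sorting the at most $2^rm$ pairs $(A,f)$ with $A\subseteq f$. Thus a round takes $2^r\poly(r,\log(mn))$ time on $O(m+n)$ processors.
\end{proof}

\section{Derandomizing the algorithm}\label{det-sec}
Propositions~\ref{indep-prop} and~\ref{psi-prop} hold for every $M\subseteq W$, so we only need a short list of sets on which $\Psi$ has nearly the right average. For a polynomial $h$ in the variables $X_v=[v\in M]$, let $\|h\|$ be the sum of the absolute values of its coefficients. This norm is subadditive and submultiplicative. The next statement is a standard consequence of the small-bias spaces of Naor \& Naor \cite{nn}; we include a proof using the construction of Alon et al.\ \cite{aghp}.

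\begin{proposition}\label{bias-prop}
Given a non-empty set $W$, an integer $k\ge1$ and $\epsilon\in(0,\frac12)$, let $N=k|W|$. In $\polylog(N/\epsilon)$ time on $\poly(N/\epsilon)$ processors, we can list $O((N/\epsilon)^2)$ subsets of $W$ with the following property. For every polynomial $h$, some listed set $M$ has $h(M)\ge\bE[h]-\epsilon\|h\|$, where the expectation is for independent marks of probability $2^{-k}$.
\end{proposition}
\begin{proof}
Let $\ell=\lceil\log_2(N/\epsilon)\rceil$, and represent $\mathbb F=\mathbb F_{2^\ell}$ by $\ell$-bit vectors, using an irreducible polynomial found by exhaustive parallel search. For each pair $(a,c)\in\mathbb F^2$ define bits $b_j=\langle a^j,c\rangle \bmod 2$ for $1\le j\le N$. Assign $k$ of these bits to each vertex, and put the vertex in $M$ if all its bits equal one.

Let $(a,c)$ be uniform. For a non-empty index set $J$, the mean of $\prod_{j\in J}(-1)^{b_j}$ is the probability that $\sum_{j\in J}a^j=0$, which is at most $N2^{-\ell}\le\epsilon$. For independent fair bits this mean is zero. A monomial of $h$ is a product of distinct factors $b_j=\frac12(1-(-1)^{b_j})$. On expanding the product, we see that its means under the two distributions differ by at most $\epsilon$. So the average of $h$ over the list is at least $\bE[h]-\epsilon\|h\|$.
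\end{proof}

\begin{proposition}\label{norm-prop}
The function $\Psi$ is a polynomial in the variables $X_v$, $v\in W$, with $\|\Psi\|\le20rnm^2$.
\end{proposition}
\begin{proof}
For $v\in W$, the polynomial $\eta_v=\beta+(1/p-\beta)X_v$ has norm $1/p$, and $(2/p)^{X_v}=1+(2/p-1)X_v$ has norm $2/p$. Recall that $y_e\le p^{|e|}$ and $y_f^{(p/2)}\le(p/2)^{|f|}$. Therefore each of
$$
y_e\,\eta(e),\qquad p^{-|e\cap f|}y_ey_f\,\eta(e\cup f),\qquad (2/p)^{|f\cap M|}\,y^{(p/2)}_f
$$
has norm at most one. Summing gives $\|\Psi\|\le2m+\frac32nm^2+8rn(m+1)\le20rnm^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{det-thm}]
We modify line~\ref{l-mark} of PHASE. Apply Proposition~\ref{bias-prop} with $2^{-k}=\theta p$ and $\epsilon=2^{-s}\gamma/(40rm^2)$; note that $k=O(s)$ and $1/\epsilon=\poly(r,m)$. Run lines \ref{l-alter}--\ref{l-add} for all listed sets $M$ in parallel, and keep the outcome with the largest new value at scale $p$.

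By Propositions~\ref{psi-prop}, \ref{gain-prop} and~\ref{norm-prop}, this value is at least
$$
\Phi_p(y)+p\gamma n-20rnm^2\epsilon\ \ge\ \Phi_p(y)+p\gamma n/2 .
$$
So every round increases $\Phi$ by at least $\gamma n/2$, and there are at most $2T=O(r^5s^2)$ rounds. We compute $Ky$ and $\Phi_p$ directly from their definitions, with one processor for each pair of edges. The numbers have the same length as before, so a round takes $\poly(r,\log(mn))$ time on $\poly(m,n)$ processors. Again, $O(\log n)$ calls to PHASE give an MIS.
\end{proof}

\section{Hypergraphs of unbounded rank}\label{general-sec}
A random half of the vertices is unlikely to contain an edge of size much more than $\log m$. This is the basis of the reduction of Bercea et al.\ \cite{bghs}, which was made deterministic in \cite{harris}. Theorem~\ref{det-thm} allows us to use it with logarithmic rank.

\begin{proof}[Proof of Theorem~\ref{nc-thm}]
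Let $r=\lceil\log_2m\rceil+2$. Suppose that $I$ is independent and that its set $U$ of free vertices is non-empty. Call an edge of $G_I$ \emph{large} if it has more than $r$ vertices. For $M\subseteq U$, let $h(M)$ be $|M|$ minus the number of large edges contained in $M$. Then $\|h\|\le m+n$, and for marks of probability $1/2$ we have
$$
\bE[h]\ge|U|/2-m2^{-r-1}\ge|U|/2-1/8 .
$$
Proposition~\ref{bias-prop} with $k=1$ and $\epsilon=1/(8(m+n))$ lets us find $M$ with $h(M)\ge|U|/2-1/4\ge|U|/4$.

Delete from $M$ one vertex of each large edge that it contains. The remaining set $M'$ has at least $|U|/4$ vertices, and $G_I[M']$ has rank $r$. Find an MIS of $G_I[M']$ by Theorem~\ref{det-thm}, in $\polylog(mn)$ time, and add it to $I$. No vertex of $M'$ is now free. Starting from $I=\emptyset$, we reach an MIS after $O(\log n)$ repetitions.
\end{proof}

\section{Conclusion}
A single quadratic potential replaces the degree and concentration analysis for hypergraph MIS, and it gives an NC algorithm for all ranks. The algorithm reads the list of edges and its running time depends on $\log m$, so there is no conflict with the lower bounds of \cite{kuw} for independence oracles.

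We have not optimized the exponents. It would be interesting to obtain polylogarithmic time with near-linear work, and to adapt the method to distributed models, where the global choice of scale in line~\ref{l-scale} is unavailable. Our unmarking rule depends on the weights, so the argument does not determine whether the original algorithms of Beame \& Luby run in polylogarithmic time for unbounded rank.

\end{document}
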